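\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[margin=3.2cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\setenumerate{label={\rm (\alph{*})}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bv}{\mathrm{BV}}
\newcommand{\sobo}{\mathrm{W}}
\newcommand{\lebe}{\mathrm{L}}
\newcommand{\hold}{\mathrm{C}}
\newcommand{\ball}{\mathrm{B}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\dH}{\,\mathrm{d}\mathcal{H}^{n-1}}
\newcommand{\F}{\mathfrak{F}}
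\newcommand{\Fb}{\overline{\mathfrak{F}}}
\newcommand{\bO}{{\partial\Omega}}
\newcommand{\cO}{\overline{\Omega}}

\begin{document}

\title[Sobolev regularity of functions of least gradient]{On the Sobolev regularity of functions of least gradient in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the least gradient problem on a bounded domain in $\R^n$ whose boundary has positive mean curvature. Boundary data in $\sobo^{1,p}$ with $1\le p\le 2$ are shown to produce minimisers in $\sobo^{1,p}$, and scalar data in $\hold^{1,\alpha}$ to produce minimisers in $\sobo^{1,2/(1-\alpha)}$. The exponents are optimal, and the estimate for $p=2$ characterises positivity of the mean curvature. These results were known only for scalar functions of two variables, where they are derived from optimal transport. The first of them holds for vector-valued maps as well, and for $p<2$ it extends to all convex radial integrands of linear growth, with no ellipticity condition.
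\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Throughout, $\Omega\subset\R^n$ is a bounded domain of class $\hold^2$, with $n\ge2$, and $N\ge 1$. For a boundary datum $g\in\lebe^1(\bO;\R^N)$, the \emph{least gradient problem} is
\begin{equation}\label{eq:LGP}
\text{to minimise}\quad |\D w|(\Omega)\quad\text{among all } w\in\bv(\Omega;\R^N)\text{ with trace } g,
\end{equation}
where the total variation is taken with respect to the Euclidean norm of $\R^{N\times n}$. Formally, its solutions satisfy
\begin{equation}\label{eq:1lap}
\di\Big(\frac{\nabla u}{|\nabla u|}\Big)=0\quad\text{in }\Omega,\qquad u=g\quad\text{on }\bO .
\end{equation}
For $N=1$ their superlevel sets have area-minimising boundaries \cite{BDG}, so that \eqref{eq:LGP} amounts to solving a whole family of Plateau problems at once. We refer to the monograph \cite{GM} for the theory and its applications. The trace is not continuous under weak-$*$ convergence in $\bv$, and \eqref{eq:LGP} can fail to have a solution even in a disc \cite{ST}. One therefore works with the following notion.

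\begin{definition}[Generalised Minimiser]\label{def:gen}
A map $u\in\bv(\Omega;\R^N)$ is a \emph{generalised minimiser} for \eqref{eq:LGP} if it minimises
$|\D w|(\Omega)+\int_{\bO}|w-g|\dH$
among all $w\in\bv(\Omega;\R^N)$.
\end{definition}

Generalised minimisers always exist, and the solutions of \eqref{eq:LGP} are precisely those with trace $g$ (see Section~\ref{sec:relax}). This paper is concerned with the question of whether Sobolev regularity passes from $g$ to $u$. For $n=2$ and $N=1$ it was answered by Dweik and Santambrogio \cite{DS}. They rotate $\D u$ by a right angle, which turns \eqref{eq:LGP} into an optimal transport problem \cite{GRS}, and then estimate the transport density along straight rays. For $n\ge3$ the level sets are curved and possibly singular hypersurfaces, and for $N\ge2$ the problem does not split into level sets at all. In both cases the question has, as far as we know, remained open, even for Lipschitz data on a ball and the conclusion $u\in\sobo^{1,1}$. We answer it for all $n$ and $N$.

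\subsection{Mean Convexity and the Range of Exponents}

We write $H$ for the sum of the principal curvatures of $\bO$, with the sign that is positive for balls, and $\nabla_\tau$ for the tangential gradient on $\bO$. Our main assumption on the domain is
\begin{equation}\label{eq:H}
H>0\qquad\text{on }\bO .
\end{equation}
It does not force $\Omega$ to be convex or simply connected. The weaker condition $H\ge0$ is necessary for \eqref{eq:LGP} to be solvable for all continuous data \cite{SWZ}. Two scalar examples in the unit ball show what can be expected under \eqref{eq:H}.

\begin{example}[No smoothing in the interior]\label{ex:ridge}
Let $\Omega=\ball(0,1)$, let $u(x)=U(x_1)$ with $U$ continuous and non-decreasing, and let $g$ be the trace of $u$. Every competitor $w$ satisfies $|\D w|(\Omega)\ge \D_1w(\Omega)=\D_1u(\Omega)=|\D u|(\Omega)$, so $u$ solves \eqref{eq:LGP}. If $U$ varies only in $[-\frac12,\frac12]$, then $u\in\sobo^{1,p}(\Omega)$ if and only if $g\in\sobo^{1,p}(\bO)$. In particular, the Cantor function gives H\"older continuous data for which $\D u$ is singular. For Lipschitz $U$, Fubini's theorem yields
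\begin{equation}\label{eq:ridge}
\int_\Omega|\nabla u|^2\dif x=\frac1{n-1}\int_{\bO}|\nabla_\tau g|^2\dH .
\end{equation}
\end{example}

\begin{example}[Loss of integrability at the boundary]\label{ex:caps}
Let $\Omega=\ball(0,1)$. There is a Lipschitz datum with a solution that lies in no $\sobo^{1,q}(\Omega)$ with $q>2$. For each $\alpha\in(0,1)$ there is a datum in $\hold^{1,\alpha}(\bO)$ with a solution that lies in no $\sobo^{1,q}(\Omega)$ with $q>2/(1-\alpha)$. The construction, modelled on the planar one in \cite{DS}, is given in Section~\ref{sec:caps}.
\end{example}

\subsection{Main Results and Discussion}

Our main theorem gives Sobolev regularity in the whole range that these examples leave for $\sobo^{1,p}$-data.

\begin{theorem}\label{thm:main}
Let $1\le p\le2$, let $g\in\sobo^{1,p}(\bO;\R^N)$, and let $u$ be any generalised minimiser for \eqref{eq:LGP}.
\begin{enumerate}
\item If $H>0$ on $\bO$, then $u\in\sobo^{1,p}(\Omega;\R^N)$, the trace of $u$ is $g$, and
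\begin{equation}\label{eq:main}
\int_\Omega|\nabla u|^p\dif x\le\Lambda\int_{\bO}|\nabla_\tau g|^p\dH
\end{equation}
with $\Lambda$ depending only on $\Omega$. For a ball of radius $R$ one can take $\Lambda=R/(n-1)$. If $N=1$ and $p=2$, then $u$ is unique.
\item If only $H\ge0$ on $\bO$, then $u\in\sobo^{1,1}(\Omega;\R^N)$ and $u=g$ holds $\mathcal H^{n-1}$-a.e.~on $\{H>0\}$. Moreover, \eqref{eq:main} remains true if the left-hand integral is taken over a compact set $K\subset\cO\setminus\{H=0\}$, with $\Lambda$ depending only on $\Omega$ and $K$.
\end{enumerate}
\end{theorem}

For $n\ge3$ the data in this theorem may be discontinuous and unbounded. By \eqref{eq:ridge}, the constant for the ball is optimal when $p=2$. For this exponent the assumption on the domain is optimal too.

\begin{proposition}\label{prop:nec}
Let $N=1$. Suppose that, for some constant $\Lambda$ and every $g\in\hold^\infty(\R^n)$, problem \eqref{eq:LGP} has a solution in $\sobo^{1,2}(\Omega)$ which satisfies \eqref{eq:main} with $p=2$. Then $H>0$ on $\bO$.
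\end{proposition}

Exponents larger than $2$ require smoother data.

\begin{theorem}\label{thm:high}
Assume \eqref{eq:H}, and let $u$ be a generalised minimiser for \eqref{eq:LGP}.
\begin{enumerate}
\item If $N=1$, $0<\alpha<1$ and $g\in\hold^{1,\alpha}(\bO)$, then $u\in\sobo^{1,p}(\Omega)$ for $p=2/(1-\alpha)$, and $\|\nabla u\|_{\lebe^p}\le C(\Omega,\alpha)\|g\|_{\hold^{1,\alpha}}$.
\item If $N\ge1$ and $g\in\hold^{1,1}(\bO;\R^N)$, then $u\in\sobo^{1,4}(\Omega;\R^N)$. In particular, $u$ is H\"older continuous on $\cO$ if $n\le3$.
\end{enumerate}
\end{theorem}

The exponent in (a) is optimal by Example~\ref{ex:caps}. Finally, the method does not depend on the homogeneity of the total variation. Consider a function
\begin{equation}\label{eq:f}
f\colon[0,\infty)\to[0,\infty)\ \text{ convex},\qquad f(0)=0,\qquad \lim_{t\to\infty}f(t)/t=1,
\end{equation}
the functional $\F[w]\coloneqq\int_\Omega f(|\nabla w|)\dif x$, and its relaxation to $\bv(\Omega;\R^N)$,
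\[
\Fb_g[w]\coloneqq\int_\Omega f(|\nabla w|)\dif x+|\D^sw|(\Omega)+\int_{\bO}|w-g|\dH .
\]

\begin{theorem}\label{thm:gen}
Assume \eqref{eq:H} and \eqref{eq:f}. Let $1\le p<2$, or let $p=2$ and $\sup_{t}(t-f(t))<\infty$. If $g\in\sobo^{1,p}(\bO;\R^N)$, then every minimiser $u$ of $\Fb_g$ lies in $\sobo^{1,p}(\Omega;\R^N)$, has trace $g$, and satisfies
\[
\int_\Omega|\nabla u|^p\dif x\le C(\Omega,f,p)\Big(1+\int_{\bO}|\nabla_\tau g|^p\dH\Big).
\]
\end{theorem}

We now compare these statements with earlier work. For $N=1$ and under \eqref{eq:H}, Sternberg, Williams and Ziemer \cite{SWZ} proved existence, uniqueness and continuity for continuous data. They also showed that data in $\hold^{0,\alpha}$ and $\hold^{1,\alpha}$ give solutions in $\hold^{0,\alpha/2}$ and $\hold^{0,(1+\alpha)/2}$, respectively. Apart from the endpoint case of $\hold^{1,1}$-data, in which the solution is Lipschitz, such estimates do not exclude a singular part of $\D u$. The attainment of $\bv$-data under mean convexity assumptions, also for systems, is due to Meyer \cite{Mey}. Thus the new part of our theorems is the Sobolev regularity, and attainment is recovered as a by-product.

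The closest result is that of Dweik and Santambrogio \cite{DS}, who proved the regularity assertions of Theorems~\ref{thm:main}(a) and~\ref{thm:high}(a) for scalar functions on uniformly convex planar domains. G\'orny \cite{Gor} obtained $\mathrm{SBV}$-regularity in the same setting. The planar method also covers anisotropic norms and non-smooth convex domains, which we do not treat. We do not know whether the exponent $4$ in Theorem~\ref{thm:high}(b) can be improved for $N\ge2$.

For non-homogeneous integrands, $\sobo^{1,1}$-regularity in the Dirichlet problem is usually deduced from ellipticity no weaker than that of the area integrand \cite{Bil,BS}. Gmeineder \cite{Gme} has recently shown that this threshold is sharp in general. Theorem~\ref{thm:gen} shows that, for radial integrands, ellipticity can be replaced entirely by conditions on the boundary and the datum.

Our strategy comes from the work of Beck, Bul\'{\i}\v{c}ek and Gmeineder \cite{BBG} on the Neumann problem, which builds on \cite{BBMS}. These authors obtain $\sobo^{1,1}$-minimisers without any quantified convexity. They differentiate a vanishing viscosity approximation, cut off in the variable $|\nabla u_k|$, and use the radial structure to exchange the cut-off for a suitable primitive, so that one more integration by parts becomes possible. In this way they show that the pointwise limit of the gradients is curl-free. As they point out, this gives no control of boundary values.

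We apply the same renormalisation to the differentiated system itself. Testing with a truncation of $\nabla u_k$ produces a vector field with non-negative divergence. After passing to a primitive of the truncation, this field is in turn the divergence of a matrix field $S$ that depends only on $\nabla u_k$. We can then integrate by parts twice against a defining function of $\Omega$. Mean convexity gives the interior term a sign, and the boundary term $S\nu\cdot\nu$ contains the factor $|\nabla_\tau g|^2$. Formally, the outcome is
\begin{equation}\label{eq:formal}
\int_\Omega\omega(|\nabla u|)\,|\nabla u|\dif x\le\Lambda\int_{\bO}\frac{\omega(|\nabla u|)}{|\nabla u|}\,|\nabla_\tau g|^2\dH
\end{equation}
for a class of increasing weights $\omega$. If $\omega(t)/t$ is non-increasing, the unknown normal derivative can be dropped from the right-hand side, and this explains the threshold $p=2$. For $p=1$ one needs weights of arbitrarily slow growth, which a refined Kato inequality makes admissible.

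Several ingredients are classical. The subsolution property of functions of $|\nabla u|$ goes back to Bernstein and, for radial systems, to Uhlenbeck \cite{Uhl}. For $\omega\equiv1$ our computation is a Pohozaev identity, and for $\omega(t)=t$ it is an instance of the weighted Reilly formula \cite{Rei,QX}. Slowly growing superlinear functions of the gradient were used by {\L}asica and Rybka \cite{LR} for Neumann problems with a fidelity term on convex domains. The idea of reaching every generalised minimiser through a perturbation in a very weak norm is taken from Beck and Schmidt \cite{BS}.

\subsection{Organisation of the Paper}

Section~\ref{sec:prelim} provides the defining function, the Kato inequality and the class of weights. Section~\ref{sec:main} contains the rigorous form of \eqref{eq:formal} and the proof of Theorem~\ref{thm:main}. Theorems~\ref{thm:high} and~\ref{thm:gen} are proved in Section~\ref{sec:ext}. The two optimality statements, Example~\ref{ex:caps} and Proposition~\ref{prop:nec}, are verified in Section~\ref{sec:app}.

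\section{Preliminaries}\label{sec:prelim}

\subsection{General Notation}

We denote by $\nu$ the outer unit normal of $\bO$, by $d$ the distance to $\bO$, and by $A:B$ the Euclidean product of matrices. For $w\in\bv$ we write $\D w=\nabla w\dif x+\D^sw$ for the Lebesgue decomposition. The class $\sobo^{1,p}_g$ consists of the maps in $\sobo^{1,p}(\Omega;\R^N)$ with trace $g$. Elements of $\hold^{1,\alpha}(\bO)$ are regarded as restrictions of functions in $\hold^{1,\alpha}(\R^n)$. Restrictions of smooth functions are dense in $\sobo^{1,p}(\bO)$ for $p<\infty$.

\subsection{The relaxed functional}\label{sec:relax}

We use the following standard result; see \cite{GMS} and \cite[Appendices A and B]{Bil}.

\begin{lemma}\label{lem:relax}
Assume \eqref{eq:f} and let $g\in\lebe^1(\bO;\R^N)$. Then $\Fb_g$ is lower semicontinuous on $\bv(\Omega;\R^N)$ with respect to $\lebe^1$-convergence. For every $w\in\bv(\Omega;\R^N)$ there are $w_k\in\sobo^{1,1}_g$ with $w_k\to w$ in $\lebe^1$ and $\F[w_k]\to\Fb_g[w]$.
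\end{lemma}

Consequently $\Fb_g$ attains its minimum, and this minimum equals the infimum of $\F$ on $\sobo^{1,1}_g$. The choice $f(t)=t$ corresponds to Definition~\ref{def:gen}.

\subsection{On mean convex domains}

Defining functions of the following kind are familiar from the theory of $(n-1)$-convex domains \cite{HL}. We include the short construction.

\begin{lemma}\label{lem:phi}
Let $H\ge0$ and let $K\subset\cO\setminus\{H=0\}$ be compact. Then there are $\varphi\in\hold^2(\cO)$ and $\Lambda>0$ such that $\varphi>0$ in $\Omega$, $\varphi=0$ and $\nabla\varphi=-\Lambda\nu$ on $\bO$, and
\begin{equation}\label{eq:phi}
(I-P):\nabla^2\varphi\le-\mathbf 1_K\quad\text{in }\cO\qquad\text{for all symmetric }P\ge0\text{ with }\tr P\le1 .
\end{equation}
For $\Omega=\ball(0,R)$ one can take $\varphi=(R^2-|x|^2)/(2n-2)$ and $\Lambda=R/(n-1)$.
\end{lemma}

\begin{proof}
By diagonalising $P$, we can write $I-P$ as a combination of matrices $I-e\otimes e$, $|e|=1$, with non-negative coefficients whose sum is at least $1$. It therefore suffices to consider $P=e\otimes e$. The statement on balls is then immediate.

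For small $d_0>0$, the function $d$ is of class $\hold^2$ on $U\coloneqq\{x\in\cO\colon d\le d_0\}$ and satisfies $\Delta d\le-H\circ\pi$ there, where $\pi$ is the nearest point projection onto $\bO$ \cite[Section~14.6]{GT}. After decreasing $d_0$, we have $H\circ\pi>0$ on $K\cap U$. Let $\kappa>\sup_U|\nabla^2d|$ and $\rho\coloneqq1-\exp(-\kappa d)$. If $e'$ is the part of $e$ orthogonal to $\nabla d$, then $\nabla^2d\,\nabla d=0$ gives
\[
(I-e\otimes e):\nabla^2\rho=\kappa\exp(-\kappa d)\big(\Delta d-\nabla^2d\,e'\cdot e'-\kappa|e'|^2\big)\le-\kappa\exp(-\kappa d)\,H\circ\pi .
\]
Choose $\tau,R>0$ such that $q\coloneqq\tau(R^2-|x|^2)$ satisfies $0<2q<1-\exp(-\kappa d_0)$ on $\cO$. Let $m\colon\R\to\R$ be smooth and convex with $m(t)=|t|$ for $|t|\ge\frac12\min_{\cO}q$, and put
\[
\varphi_0\coloneqq\tfrac12\big(\rho+q-m(\rho-q)\big)\ \text{ in }U,\qquad\varphi_0\coloneqq q\ \text{ in }\Omega\setminus U .
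\]
Then $\varphi_0=\rho$ near $\bO$ and $\varphi_0=q$ near $\{d=d_0\}$, so $\varphi_0\in\hold^2(\cO)$. In $U$ we have $\nabla^2\varphi_0\le\frac{1-m'}2\nabla^2\rho+\frac{1+m'}2\nabla^2q$ with $|m'|\le1$. Hence a large multiple $\varphi$ of $\varphi_0$ satisfies \eqref{eq:phi}. It is superharmonic, and therefore positive in $\Omega$.
\end{proof}

\subsection{A refined Kato inequality}

For a Sobolev map $w$ we set $V\coloneqq|\nabla w|$ and, on $\{V>0\}$,
\begin{equation}\label{eq:Pi}
\Pi\coloneqq V^{-2}\,(\partial_iw\cdot\partial_jw)_{i,j=1}^n .
\end{equation}
This matrix is symmetric and non-negative, with trace $1$.

\begin{lemma}\label{lem:kato}
If $w\in\sobo^{2,2}(\Omega;\R^N)$, then a.e.~on $\{V>0\}$
\[
|\nabla^2w|^2-|\nabla V|^2\ge\tfrac12\,(I-\Pi)\nabla V\cdot\nabla V .
\]
\end{lemma}

\begin{proof}
At a given point, rotate the coordinates so that $\nabla V=\lambda e_1$, and let $\theta\coloneqq\Pi_{11}\in[0,1]$. Since $\lambda=V^{-1}\sum_s\partial_sw\cdot\partial_1\partial_sw$, the Cauchy--Schwarz inequality gives
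\[
\lambda^2\le\Big(\theta+\frac{1-\theta}2\Big)\Big(|\partial_1^2w|^2+2\sum_{s>1}|\partial_1\partial_sw|^2\Big)\le\frac{1+\theta}2|\nabla^2w|^2 .
\]
Thus $|\nabla^2w|^2-\lambda^2\ge\frac{1-\theta}{1+\theta}\lambda^2\ge\frac12(1-\theta)\lambda^2$.
\end{proof}

\subsection{Weights}

\begin{definition}
A \emph{weight} is a function $\omega\colon[0,\infty)\to[0,\infty)$ of the form
\[
\omega(t)=\omega(0)+\int_0^t\mu(s)s^{-3/2}\dif s
\]
with $\mu\ge0$ non-decreasing. For $M>0$, its \emph{truncation} $\omega_M$ is obtained by replacing $\mu$ with $\min\{\mu,M\}$, and we put $b_M(t)\coloneqq t^{-1/2}\min\{\mu(t),M\}$.
\end{definition}

Each $\omega_M$ is bounded and non-decreasing, and $\omega_M\nearrow\omega$ as $M\to\infty$. The function $b_M$ equals $t\omega_M'$ a.e.~and tends to zero at infinity. It is bounded because $b_M(t)\le\omega_M(4t)$. Moreover, $t\mapsto t\omega_M(t)$ is convex, since $(t\omega_M)''=t^{-1}(tb_M)'\ge0$ in the sense of distributions. All powers $t^{q-1}$ with $q\ge1$ are weights. We also need a version of the de la Vall\'ee Poussin criterion.

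\begin{lemma}\label{lem:dlvp}
Let $(G_k)$ be a convergent sequence of non-negative functions in $\lebe^1(\bO)$, and let $\ell\ge1$. There is an unbounded weight $\omega$ with $\omega=1$ on $[0,\ell]$, $t\omega'\le\frac12\omega$, and
\[
\int_{\bO}\omega(G_k)G_k\dH\le1+\int_{\bO}G_k\dH\qquad\text{for all }k .
\]
\end{lemma}

\begin{proof}
By equi-integrability there are $\ell_1\ge\ell$ and $\ell_{j+1}\ge4\ell_j$ with $\int_{\{G_k>\ell_j\}}G_k\dH\le2^{-j}$ for all $j$ and $k$. Put $\omega(t)\coloneqq1+\frac12\sum_j(1-\sqrt{\ell_j/t})_+$. This is the weight with $\mu(t)=\frac14\sum_{\ell_j<t}\sqrt{\ell_j}\le\frac12\sqrt t$, and the claims follow.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:main}

In this section $H\ge0$, and $K$, $\varphi$ and $\Lambda$ are as in Lemma~\ref{lem:phi}. With Theorem~\ref{thm:gen} in mind, we allow any $f$ satisfying \eqref{eq:f} up to and including Proposition~\ref{prop:key}.

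\subsection{The approximate problems}\label{sec:approx}

Fix a minimiser $u$ of $\Fb_g$ and maps $g_k\in\hold^\infty(\R^n;\R^N)$ with $g_k\to g$ in $\sobo^{1,1}(\bO;\R^N)$. There are $w_k\in g_k+\hold_c^\infty(\Omega;\R^N)$ with
\[
w_k\to u\ \text{ in }\lebe^1(\Omega;\R^N),\qquad\F[w_k]\to\Fb_g[u].
\]
To find them, take the sequence from Lemma~\ref{lem:relax}, add extensions of $g_k-g$ that tend to zero in $\sobo^{1,1}(\Omega;\R^N)$, and use the density of $\hold_c^\infty$ in $\sobo_0^{1,1}$. We set
\begin{equation}\label{eq:delta}
G_k\coloneqq|\nabla_\tau g_k|,\qquad\delta_k\coloneqq k^{-1}\big(1+\|\nabla w_k\|_{\lebe^2(\Omega)}^2+\|G_k\|^2_{\lebe^2(\bO)}\big)^{-1}.
\end{equation}
Next we convolve $f(|\cdot|)$ on $\R$ with a smooth even mollifier that is supported in $[-1/k,1/k]$ and non-increasing on $[0,\infty)$, and we subtract the value at $0$. The resulting function $\tilde f_k$ is smooth, even and convex, and on $[0,\infty)$ it satisfies $0\le\tilde f_k'\le1$ and $|\tilde f_k-f|\le2/k$. Put
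\[
f_k(t)\coloneqq\tilde f_k(t)+\tfrac12\delta_kt^2,\qquad a_k(t)\coloneqq f_k'(t)/t .
\]
The function $a_k$ is smooth and even, with $\delta_k\le a_k(t)\le t^{-1}+\delta_k$ for $t>0$. The map $z\mapsto a_k(|z|)z$ is Lipschitz and strongly monotone. Since $|a_k'|\le t^{-1}\tilde f_k''+t^{-2}$, we have $a_k'/a_k\in\lebe^1(0,\infty)$.

\begin{lemma}\label{lem:approx}
There are $u_k\in\sobo^{2,2}(\Omega;\R^N)$ and $h_k\in\hold^1(\cO;\R^N)$, with $h_k=0$ on $\bO$, such that
\begin{equation}\label{eq:EL}
\di\big(a_k(|\nabla u_k|)\nabla u_k\big)=h_k\ \text{ in }\Omega,\qquad u_k=g_k\ \text{ on }\bO .
\end{equation}
The sequence $(u_k)$ is bounded in $\sobo^{1,1}(\Omega;\R^N)$, and
\begin{equation}\label{eq:conv}
u_k\to u\ \text{ in }\lebe^1,\qquad\delta_k\int_\Omega|\nabla u_k|^2\dif x\to0,\qquad\|h_k\|_{\hold^1}\to0 .
\end{equation}
If $u$ is the only minimiser of $\Fb_g$, one can take $h_k=0$.
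\end{lemma}

\begin{proof}
Choose $\zeta_j\in\hold_c^\infty(\Omega;\R^N)$, $j\ge1$, with $\|\zeta_j\|_{\hold^1}\le1$, which separate the points of $\lebe^1(\Omega;\R^N)$. Let
\[
\mathfrak P[w]\coloneqq\frac12\sum_j2^{-j}\Big(\int_\Omega(w-u)\cdot\zeta_j\dif x\Big)^2 .
\]
By the direct method, $\int_\Omega f_k(|\nabla w|)\dif x+\mathfrak P[w]$ has a minimiser $u_k$ in $\sobo^{1,2}_{g_k}$. It solves \eqref{eq:EL} with
\[
h_k\coloneqq\sum_j2^{-j}\zeta_j\int_\Omega(u_k-u)\cdot\zeta_j\dif x,\qquad\|h_k\|_{\hold^1}\le\|u_k-u\|_{\lebe^1}.
\]
The coefficient field is Lipschitz and strongly monotone, $g_k$ is smooth, and $\bO$ is of class $\hold^2$. Hence $u_k\in\sobo^{2,2}(\Omega;\R^N)$ by the standard difference quotient argument up to the boundary; see \cite[Chapter~8]{Giu}.

Comparison with $w_k$ gives
\[
\F[u_k]+\frac{\delta_k}2\int_\Omega|\nabla u_k|^2\dif x+\mathfrak P[u_k]\le\Fb_g[u]+o(1),
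\]
while $\F[u_k]=\Fb_g[u_k]-\|g_k-g\|_{\lebe^1(\bO)}\ge\Fb_g[u]-o(1)$. So the second and third terms on the left tend to zero, and $(u_k)$ is a minimising sequence for $\Fb_g$. It is therefore bounded in $\sobo^{1,1}$ and precompact in $\lebe^1$. Every cluster point $w$ satisfies $\mathfrak P[w]=0$, that is, $w=u$. This proves \eqref{eq:conv}. If $u$ is the only minimiser, we omit $\mathfrak P$ and identify the cluster points by lower semicontinuity.
\end{proof}

We write $V_k\coloneqq|\nabla u_k|$, both in $\Omega$ and for the trace on $\bO$. On $\bO$ we have
\begin{equation}\label{eq:VG}
V_k^2=|\partial_\nu u_k|^2+G_k^2 .
\end{equation}
Boundary integrands that contain the factor $G_k^2$ are understood to vanish where $G_k=0$.

\subsection{A Priori Estimates}

All our regularity results rest on the following renormalised estimate. Its constants do not involve the ellipticity of $f_k$.

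\begin{proposition}\label{prop:key}
Let $b\colon(0,\infty)\to[0,\infty)$ be bounded, with $\sqrt t\,b(t)$ non-decreasing. Let $\beta$ and $\gamma$ be locally Lipschitz functions on $[0,\infty)$ with
\begin{equation}\label{eq:betagamma}
\beta'=-b\,\frac{a_k'}{a_k}=b\,\Big(\frac1t-\frac{f_k''}{f_k'}\Big),\qquad\gamma'=(b-\beta)\,tf_k'',\qquad\gamma(0)=0,
\end{equation}
and suppose that $\beta\ge0$. Then, with $C_0$ depending only on $\varphi$,
\begin{equation}\label{eq:key}
\begin{split}
\int_K\beta(V_k)f_k'(V_k)V_k\dif x&\le\Lambda\int_{\bO}\big[\beta(V_k)a_k(V_k)G_k^2+\gamma(V_k)\big]\dH\\
&\quad+C_0\int_\Omega|\gamma(V_k)|\dif x+C_0\|h_k\|_{\hold^1}\int_\Omega(b+\beta)(V_k)\,V_k\dif x .
\end{split}
\end{equation}
\end{proposition}

\begin{proof}
In this proof we drop the index $k$, and all functions of $t$ are evaluated at $V$. Let $\sigma\coloneqq a\nabla u\in\sobo^{1,2}(\Omega;\R^{N\times n})$, and let $\Pi$ be given by \eqref{eq:Pi} with $w=u$. Since $\nabla^2u=0$ a.e.~on $\{V=0\}$, it suffices to carry out pointwise computations on $\{V>0\}$. Note that $\beta$ is bounded, because $a'/a$ is integrable. Until the last step we assume in addition that $b$ is smooth and vanishes near $0$, and that $tb'$ is bounded. The sign of $\beta$ is used only at the very end.

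\emph{Step 1: The differentiated system.} By \eqref{eq:EL},
\[
\int_\Omega\partial_s\sigma:\nabla\zeta\dif x=-\int_\Omega\partial_sh\cdot\zeta\dif x\qquad\text{for all }\zeta\in\sobo^{1,2}_0(\Omega;\R^N).
\]
The map $z\mapsto b(|z|)z$ is smooth and Lipschitz, so $\zeta=\varphi\,b\,\partial_su$ is admissible. Summing over $s$, we obtain
\begin{equation}\label{eq:tested}
\int_\Omega\varphi\,\mathcal D\dif x+\int_\Omega b\,X\cdot\nabla\varphi\dif x=-\int_\Omega\varphi\,b\,\nabla h:\nabla u\dif x,
\end{equation}
where, with $\sigma_i=a\,\partial_iu$,
\[
X_i\coloneqq\sum_s\partial_su\cdot\partial_s\sigma_i,\qquad\mathcal D\coloneqq b\sum_s\partial_s\sigma:\partial_s\nabla u+b'\,X\cdot\nabla V .
\]
We have $\partial_s\sigma_i=a\,\partial_s\partial_iu+a'\,\partial_sV\,\partial_iu$, $aV=f'$ and $a'V^2=Vf''-f'$. Therefore
\begin{equation}\label{eq:X}
X=f'\,(I-\Pi)\nabla V+Vf''\,\Pi\nabla V,
\end{equation}
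and in particular $X\cdot\nabla V\ge0$. By Lemma~\ref{lem:kato} and $\Pi\le I$,
\[
\sum_s\partial_s\sigma:\partial_s\nabla u=\frac{f'}V\big(|\nabla^2u|^2-|\nabla V|^2\big)+f''|\nabla V|^2\ge\frac1{2V}\,X\cdot\nabla V .
\]
The monotonicity of $\sqrt t\,b$ now gives
\begin{equation}\label{eq:D}
\mathcal D\ge\Big(b'+\frac b{2V}\Big)X\cdot\nabla V\ge0 .
\end{equation}

\emph{Step 2: The field $bX$ as a divergence.} The energy-momentum tensor
\[
T\coloneqq fI-(\nabla u)^{\mathsf T}\sigma=fI-Vf'\,\Pi
\]
satisfies $\di T=-(\nabla u)^{\mathsf T}h$, by the chain rule and \eqref{eq:EL}. We define
\[
S\coloneqq\gamma I+\beta\,Vf'\,(I-\Pi)=\beta T+\eta I,\qquad\eta(t)\coloneqq\gamma(t)+\beta(t)\big(tf'(t)-f(t)\big).
\]
From \eqref{eq:betagamma} we get $\eta'=b\,tf''+\beta'(tf'-f)$ and $\beta'tf'=b(f'-tf'')$. In view of \eqref{eq:X}, it follows that
\begin{equation}\label{eq:divS}
\di S+\beta\,(\nabla u)^{\mathsf T}h=\beta'\,T\nabla V+\eta'\nabla V=\beta'Vf'\,(I-\Pi)\nabla V+b\,Vf''\,\nabla V=bX .
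\end{equation}

\emph{Step 3: The second integration by parts.} We have $S=\mathcal S(\nabla u)$ for a $\hold^1$-function $\mathcal S$ whose derivative grows at most linearly. As $\nabla u\in\sobo^{1,2}$, the field $S$ lies in $\sobo^{1,1}(\Omega;\R^{n\times n})$, and its trace is obtained by applying $\mathcal S$ to the trace of $\nabla u$. By \eqref{eq:VG}, $V^2(1-\Pi\nu\cdot\nu)=G^2$ on $\bO$, and so
\[
S\nu\cdot\nabla\varphi=-\Lambda\,S\nu\cdot\nu=-\Lambda\,(\gamma+\beta aG^2)\qquad\text{on }\bO .
\]
We insert \eqref{eq:D} and \eqref{eq:divS} into \eqref{eq:tested} and apply the divergence theorem. This yields
\begin{equation}\label{eq:Sineq}
-\int_\Omega S:\nabla^2\varphi\dif x\le\Lambda\int_{\bO}(\gamma+\beta aG^2)\dH+C(\varphi)\|h\|_{\hold^1}\int_\Omega(b+|\beta|)V\dif x .
\end{equation}

\emph{Step 4: Conclusion.} For general $b$ and $0<\varepsilon<\frac12$, let $b_\varepsilon(t)$ be the average of $(b\mathbf 1_{(\varepsilon,\infty)})(st)$ with respect to a smooth probability density in $s$ supported in $(1-\varepsilon,1)$. Then $b_\varepsilon$ satisfies all assumptions used so far, $b_\varepsilon\le2b$, and $b_\varepsilon\to b$ a.e. Define $\beta_\varepsilon$ and $\gamma_\varepsilon$ by \eqref{eq:betagamma} with $\beta_\varepsilon(0)=\beta(0)$. Then $\beta_\varepsilon\to\beta$ uniformly and $\gamma_\varepsilon\to\gamma$ pointwise, with $|\gamma_\varepsilon(t)|\le Ct^2$ uniformly in $\varepsilon$. Since $V$ is square integrable on $\Omega$ and on $\bO$, dominated convergence gives \eqref{eq:Sineq} for $b$, with the constant doubled. Finally, $\beta\ge0$ and \eqref{eq:phi} imply
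\[
-S:\nabla^2\varphi\ge\beta f'V\mathbf 1_K-|\gamma|\,|\Delta\varphi| ,
\]
and \eqref{eq:key} follows.
\end{proof}

For the rest of this section let $f(t)=t$. Then $\tilde f_k'$ is concave on $[0,\infty)$ and equal to $1$ on $[1/k,\infty)$. Hence
\begin{equation}\label{eq:TV}
0\le-\frac{ta_k'}{a_k}\le1,\qquad-\frac{ta_k'}{a_k}=\frac1{1+\delta_kt}\ \text{ for }t\ge\frac1k,\qquad\int_0^\infty t\tilde f_k''\dif t\le\frac1k .
\end{equation}

\begin{corollary}\label{cor:key}
Let $f(t)=t$. For every weight $\omega$ and every $M>0$,
\[
\limsup_{k\to\infty}\int_K\omega_M(V_k)V_k\dif x\le\Lambda\limsup_{k\to\infty}\int_{\bO}\frac{\omega(V_k)}{V_k}\,G_k^2\dH .
\]
\end{corollary}

\begin{proof}
We may assume $\omega_M\not\equiv0$. Let $\beta_k$ and $\gamma_k$ solve \eqref{eq:betagamma} with $b=b_M$ and $\beta_k(0)=\omega(0)$. By \eqref{eq:TV} and the integrability of $b_M(t)/t$, we have $0\le\beta_k\le\omega_M$ and $\beta_k\to\omega_M$ uniformly. As $b_M$ tends to zero at infinity, there is $t_0$ such that $b_M\le\beta_k$ on $[t_0,\infty)$ for all large $k$. Using $f_k''=\tilde f_k''+\delta_k$ and \eqref{eq:TV} again, we obtain for these $k$ and all $t\ge0$
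\[
\gamma_k(t)\le C(k^{-1}+\delta_k),\qquad|\gamma_k(t)|\le C(k^{-1}+\delta_kt^2),
\]
with $C$ independent of $k$. Moreover, $tf_k'(t)\ge t-1/k$ and $\beta_k(t)a_k(t)\le\omega(t)/t+C\delta_k$. We insert these bounds into \eqref{eq:key}. All error terms tend to zero by \eqref{eq:delta} and Lemma~\ref{lem:approx}.
\end{proof}

\subsection{Regularity and Uniqueness}

\begin{proof}[Proof of the regularity assertions of Theorem~\ref{thm:main}]
Let $\omega$ be the weight given by Lemma~\ref{lem:dlvp} for $(G_k)$ and $\ell=1$. Since $\omega(t)/t$ is non-increasing and $V_k\ge G_k$ on $\bO$, the boundary integrand in Corollary~\ref{cor:key} is at most $\omega(G_k)G_k$, and its integral is bounded. Letting $M\to\infty$, we find
\[
\limsup_{k\to\infty}\int_{K\cap\{V_k>t\}}V_k\dif x\le\frac C{\omega(t)}\qquad\text{for all }t>0 .
\]
As $\omega$ is unbounded, $(\nabla u_k)$ is equi-integrable on every compact set $K\subset\cO\setminus\{H=0\}$. By the Dunford--Pettis theorem and \eqref{eq:conv},
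\[
\zeta u_k\rightharpoonup\zeta u\quad\text{weakly in }\sobo^{1,1}(\Omega;\R^N)\qquad\text{for all }\zeta\in\hold^1_c(\R^n\setminus\{H=0\}).
\]
Hence $\D^su=0$ in $\Omega$, that is, $u\in\sobo^{1,1}(\Omega;\R^N)$. The trace operator is weakly continuous on $\sobo^{1,1}$, so $u=g$ a.e.~on $\{H>0\}$.

Now let $q\ge1$ and apply Corollary~\ref{cor:key} to $\omega(t)=t^{q-1}$. The convex function $z\mapsto|z|\,\omega_M(|z|)$ defines a weakly lower semicontinuous integral on $\lebe^1(K;\R^{N\times n})$. Letting first $k\to\infty$ and then $M\to\infty$, we arrive at
\begin{equation}\label{eq:q}
\int_K|\nabla u|^q\dif x\le\Lambda\limsup_{k\to\infty}\int_{\bO}V_k^{q-2}G_k^2\dH\qquad\text{for every }q\ge1 .
\end{equation}
For $q=p\le2$, the integrand on the right is at most $G_k^p$. Choosing the $g_k$ so that $g_k\to g$ in $\sobo^{1,p}(\bO;\R^N)$, we obtain part (b). If $H>0$, the choice $K=\cO$ gives part (a), except for uniqueness.
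\end{proof}

\begin{proof}[Proof of uniqueness for $N=1$ and $p=2$]
Let $w_1$ and $w_2$ be generalised minimisers. By what we have shown, both belong to $\sobo^{1,2}_g$. Put $w\coloneqq\frac12(w_1+w_2)$ and $v\coloneqq w_1-w_2\in\sobo^{1,2}_0(\Omega)$. Then $w$ is a minimiser too, so $|\nabla w_1+\nabla w_2|=|\nabla w_1|+|\nabla w_2|$ a.e. Hence $\nabla v$ is a.e.~a scalar multiple of $\nabla w$.

Let $T\coloneqq|\nabla w|(I-\Pi)$, with $\Pi$ as in \eqref{eq:Pi} and $T=0$ where $\nabla w=0$. Then $T\in\lebe^2$, and $T\nabla v=0$ because $N=1$. Inner variations of $w$ give $\int_\Omega T:\nabla\xi\dif x=0$ for all $\xi\in\hold_c^\infty(\Omega;\R^n)$, and by density for all $\xi\in\sobo_0^{1,2}(\Omega;\R^n)$. With $\xi(x)=\min\{|v(x)|,1\}\,x$ we obtain
\[
(n-1)\int_\Omega\min\{|v|,1\}\,|\nabla w|\dif x=0 .
\]
Thus $\nabla v=0$ a.e.~on $\{v\ne0\}$, and hence a.e.~in $\Omega$. It follows that $v=0$.
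\end{proof}

\section{Higher Exponents and General Integrands}\label{sec:ext}

In this section we assume \eqref{eq:H} and take $K=\cO$ in Lemma~\ref{lem:phi}. By \eqref{eq:q}, Theorem~\ref{thm:high} reduces to estimates for $V_k$ on the boundary.

\subsection{A Boundary Gradient Estimate}

In the scalar case we use a barrier of Hopf type. The point of the construction is the precise power of $L$ in the bound for the normal derivative.

\begin{lemma}\label{lem:barrier}
Let $0<\alpha<1$, $L\ge1$ and $x_0\in\bO$, and let $\xi$ be a unit tangent vector at $x_0$. There is $w\in\hold^1(\cO)\cap\hold^2(\Omega)$ with
\[
w(x)=\xi\cdot(x-x_0)+L|x-x_0|^{1+\alpha}\ \text{ on }\bO,\qquad|\partial_\nu w(x_0)|\le C(\Omega,\alpha)L^{1/\alpha},
\]
and such that $(I-\lambda\,e\otimes e):\nabla^2w(x)\le0$ whenever $x\in\Omega$, $\lambda\in[0,1]$, $|e|=1$ and $\nabla w(x)=|\nabla w(x)|\,e$.
\end{lemma}

\begin{proof}
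We may assume $x_0=0$. Put $A\coloneqq(512n+2)/\alpha$, and let $0<\varepsilon\le1/(2A)$ be a constant depending only on $\Omega$ and $\alpha$, to be fixed below. We define
\[
r\coloneqq(\varepsilon/L)^{1/\alpha}\le\varepsilon,\qquad\chi(s)\coloneqq\frac{rs}{r+s},\qquad\psi(s)\coloneqq\int_0^s\chi(t)^\alpha\dif t\qquad(s\ge0),
\]
and, with $y\coloneqq\varphi/r$ and $R\coloneqq(|x|^2+\chi(y)^2)^{1/2}$,
\[
w\coloneqq\xi\cdot x+y+L\,R^{1+\alpha}-LA\,\psi(y).
\]
This function has the stated regularity and boundary values, and $|\partial_\nu w(0)|=\Lambda/r$.

Let $Q\coloneqq I-\lambda\,e\otimes e$ and $m\coloneqq Q\nabla y\cdot\nabla y\ge0$. By \eqref{eq:phi}, $Q:\nabla^2y\le-1/r$. The Hessian of $Z\mapsto|Z|^{1+\alpha}$ on $\R^{n+1}$ is at most $2|Z|^{\alpha-1}I$. Since $\chi\ge0$, $0<\chi'\le1$ and $\chi''\le0$, the chain rule gives
\[
Q:\nabla^2(R^{1+\alpha})\le2R^{\alpha-1}\big(n+\chi'(y)\,m\big).
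\]
Moreover, $LA\psi'\le LAr^\alpha\le\frac12$ and $\psi''(y)\ge\alpha R^{\alpha-1}\chi'(y)$. By the choice of $A$,
\begin{equation}\label{eq:barrier}
Q:\nabla^2w\le-\frac1{2r}+2nLR^{\alpha-1}\big(1-256\,\chi'(y)\,m\big).
\end{equation}
If $R\ge r/2$, then $2nLR^{\alpha-1}\le4n\varepsilon/r\le1/(2r)$, and the right-hand side is non-positive.

If $R<r/2$, then $|x|<\varepsilon$ and $y<r$, so $\chi'(y)\ge\frac14$. In this region $\nabla w=\tilde\xi+\vartheta\nabla y$ with $|\tilde\xi-\xi|\le2\varepsilon$ and $\frac12\le\vartheta\le2$. The gradient $\nabla\varphi$ is uniformly continuous, and $\nabla\varphi(0)=-\Lambda\nu(0)$ is orthogonal to $\xi$. We can therefore fix $\varepsilon$ so small that $|\nabla y|\ge1$ and $|\nabla y\wedge\tilde\xi|\ge\frac12|\nabla y|$ in this region. Then $0<|\nabla w|\le4|\nabla y|$ and
\[
m\ge|\nabla y\wedge e|^2=\frac{|\nabla y\wedge\tilde\xi|^2}{|\nabla w|^2}\ge\frac1{64}.
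\]
So the right-hand side of \eqref{eq:barrier} is non-positive here as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:high}\textup{(a)}]
By Theorem~\ref{thm:main}, $u$ is unique, so we may use Lemma~\ref{lem:approx} with $h_k=0$. Each $u_k$ is then continuous in $\Omega$ by De Giorgi's theorem. We take for $g_k$ mollifications of a $\hold^{1,\alpha}$-extension of $g$. Since $|\nu(x_0)\cdot(x-x_0)|\le C|x-x_0|^2$ for $x,x_0\in\bO$, there is $E\le C\|g\|_{\hold^{1,\alpha}}$ such that $G_k\le E$ and
\[
|g_k(x)-g_k(x_0)-\nabla_\tau g_k(x_0)\cdot(x-x_0)|\le E|x-x_0|^{1+\alpha}\qquad\text{for all }x,x_0\in\bO\text{ and all }k .
\]
Fix $x_0$ with $G\coloneqq G_k(x_0)>0$. Let $w_\pm$ be the functions from Lemma~\ref{lem:barrier} for $\xi=\pm\nabla_\tau g_k(x_0)/G$ and $L=E/G$. For a $\hold^2$-function $v$ with $\nabla v=|\nabla v|e$ we have
\[
\di\big(a_k(|\nabla v|)\nabla v\big)=a_k(|\nabla v|)\,(I-\lambda\,e\otimes e):\nabla^2v,
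\]
where $\lambda$ is the value of $-ta_k'/a_k$ at $|\nabla v|$. By \eqref{eq:TV}, $\lambda\in[0,1]$. Hence $Gw_\pm$ are supersolutions, and the weak comparison principle gives
\[
-Gw_-\le u_k-g_k(x_0)\le Gw_+\qquad\text{in }\Omega .
\]
As $u_k\in\sobo^{2,2}(\Omega)$, the difference quotients of $u_k$ along the normal at $x_0$ converge to $\partial_\nu u_k(x_0)$ for a.e.~$x_0\in\bO$. We conclude that $V_k\le CG_k(E/G_k)^{1/\alpha}$ a.e.~on $\{G_k>0\}$. For $p=2/(1-\alpha)$ we have $(p-2)/\alpha=p$, and therefore $V_k^{p-2}G_k^2\le CE^p$ a.e.~on $\bO$. The claim follows from \eqref{eq:q}.
\end{proof}

\subsection{Vector-Valued Maps}

For systems we replace the comparison principle by Reilly's formula \cite{Rei}. In the form given in \cite[Theorem~3.1.1.1]{Gri}, it applies to each component of $u_k\in\sobo^{2,2}(\Omega;\R^N)$ and yields
\begin{multline}\label{eq:reilly}
\int_\Omega\big(|\Delta u_k|^2-|\nabla^2u_k|^2\big)\dif x\\
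=\int_{\bO}\big(H|\partial_\nu u_k|^2+2\,\partial_\nu u_k\cdot\Delta_\tau g_k+\mathrm{II}(\nabla_\tau g_k,\nabla_\tau g_k)\big)\dH .
\end{multline}
Here $\Delta_\tau$ is the Laplace--Beltrami operator and $\mathrm{II}$ is the second fundamental form of $\bO$.

\begin{proof}[Proof of Theorem~\ref{thm:high}\textup{(b)}]
We choose $(g_k)$ bounded in $\hold^2(\cO;\R^N)$. By \eqref{eq:TV}, the bounded function $1/a_k$ is non-decreasing, and $1/a_k(t)\le1+t$. So Proposition~\ref{prop:key} applies with $b=\beta=1/a_k$ and $\gamma=0$, and gives
\[
\int_\Omega V_k^2\dif x\le\Lambda\int_{\bO}G_k^2\dH+2C_0\|h_k\|_{\hold^1}\int_\Omega(1+V_k)V_k\dif x .
\]
Hence $(V_k)$ is bounded in $\lebe^2(\Omega)$. By \eqref{eq:EL},
\[
\Delta u_k=Y_k+\frac{h_k}{a_k(V_k)},\qquad Y_k\coloneqq-\frac{a_k'(V_k)}{a_k(V_k)}\,\nabla u_k\nabla V_k ,
\]
and $|Y_k|\le|\nabla V_k|\le|\nabla^2u_k|$ by \eqref{eq:TV}. It follows that
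\[
|\Delta u_k|^2-|\nabla^2u_k|^2\le|\Delta u_k|^2-|Y_k|^2=\frac{\Delta u_k+Y_k}{a_k(V_k)}\cdot h_k=\di\Big(\frac{\nabla u_k}{a_k(V_k)}\Big)\cdot h_k .
\]
Since $h_k=0$ on $\bO$, an integration by parts bounds the left-hand side of \eqref{eq:reilly} from above by $\|h_k\|_{\hold^1}\int_\Omega(1+V_k)V_k\dif x$, which tends to zero. By \eqref{eq:H} and Young's inequality, $(V_k)$ is thus bounded in $\lebe^2(\bO)$. As the $G_k$ are uniformly bounded, \eqref{eq:q} with $q=4$ gives $\nabla u\in\lebe^4$. The last assertion follows from Morrey's embedding.
\end{proof}

\subsection{General Integrands of Linear Growth}

When $f$ is not homogeneous, the terms in \eqref{eq:key} that involve $\gamma$ no longer vanish in the limit. We choose the weight so that $\gamma$ is non-positive and of lower order.

\begin{proof}[Proof of Theorem~\ref{thm:gen}]
We use Section~\ref{sec:approx} with $g_k\to g$ in $\sobo^{1,p}(\bO;\R^N)$. Put $\theta\coloneqq p-1$ if $1<p<2$ and $\theta\coloneqq\frac12$ otherwise, and let $\epsilon\coloneqq(1-\theta)/3$. We fix $\ell\ge2$, depending only on $f$ and $p$, such that $\tilde f_k'\ge1-\epsilon$ on $[\ell,\infty)$ for all $k$. If $p=2$, then $\int_0^\infty t\dif f'(t)\le\sup_t(t-f(t))<\infty$, and we can also require $\int_\ell^\infty t\tilde f_k''\dif t\le\frac14$ for all $k$.

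For $p=1$ let $\omega$ be the weight from Lemma~\ref{lem:dlvp}. Otherwise let
\[
\omega(t)\coloneqq\max\{1,(t/\ell)^{p-1}\}\quad\text{if }1<p<2,\qquad\omega(t)\coloneqq1+\max\{t,\ell\}\quad\text{if }p=2 .
\]
In each case $\omega\ge1$ is an unbounded weight which is constant on $[0,\ell]$, the quotient $\omega(t)/t$ is non-increasing, and $\omega(t)\le2t$ for $t\ge\ell$. We also have
\begin{equation}\label{eq:bM}
b_M\le\theta\,\omega_M\quad\text{if }p<2,\qquad b_M\le\min\{t,\omega_M-1\}\quad\text{if }p=2 .
\end{equation}
Indeed, this is clear up to the point at which $\mu$ reaches $M$, and beyond that point $b_M$ decreases while $\omega_M$ increases.

Let $\beta_k$ and $\gamma_k$ solve \eqref{eq:betagamma} with $b=b_M$ and $\beta_k(0)=\omega(0)$. Explicitly,
\[
\beta_k(t)=\omega(0)+\int_0^t\frac{b_M(s)}s\,\frac{\tilde f_k'(s)}{\tilde f_k'(s)+\delta_ks}\dif s-\int_0^tb_M(s)\,\frac{\tilde f_k''(s)}{f_k'(s)}\dif s .
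\]
The sum of the first two terms is at most $\omega_M$ and converges to $\omega_M$ uniformly. The last integral is non-negative. By \eqref{eq:bM} and the choice of $\ell$, it is at most $2\epsilon\,\omega_M(t)$ if $p<2$ and at most $\frac12$ if $p=2$. For large $k$ we therefore have $\beta_k\ge\theta\omega_M$ in the first case and $\beta_k\ge\omega_M-1$ in the second. In both cases
\[
\max\{b_M,\theta\omega_M\}\le\beta_k\le\omega_M .
\]
Consequently $\gamma_k\le0$ and
\[
|\gamma_k(t)|\le\omega_M(t)\big(tf_k'(t)-f_k(t)\big)\le\omega_M(t)\big(t-f(t)+2+\delta_kt^2\big).
\]
By \eqref{eq:f} there is $t_0\ge\ell$ with $C_0(t-f(t)+2)\le\theta t/4$ for $t\ge t_0$. Since $f_k'\ge\frac12$ on $[t_0,\infty)$, we obtain for all $t\ge0$
\[
\beta_k(t)f_k'(t)\,t-C_0|\gamma_k(t)|\ge\tfrac\theta4\,\omega_M(t)\,t-C-C_M\delta_kt^2,
\]
where $C=C(\Omega,f,p)$ and $C_M$ is independent of $k$. On $\bO$ we have
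\[
\beta_k(V_k)a_k(V_k)G_k^2+\gamma_k(V_k)\le\omega(G_k)G_k+C_M\delta_kG_k^2 .
\]
Proposition~\ref{prop:key}, \eqref{eq:delta} and Lemma~\ref{lem:approx} now give
\[
\limsup_{k\to\infty}\int_\Omega\omega_M(V_k)V_k\dif x\le C(\Omega,f,p)\Big(1+\int_{\bO}|\nabla_\tau g|^p\dH\Big)\qquad\text{for every }M .
\]
As in the proof of Theorem~\ref{thm:main}, it follows that $(\nabla u_k)$ is equi-integrable, that $u\in\sobo^{1,1}_g$, and that $\int_\Omega\omega(|\nabla u|)|\nabla u|\dif x$ obeys the same bound. Since $t^p\le\ell^{p-1}t\,\omega(t)$, the proof is complete.
\end{proof}

\section{Appendix}\label{sec:app}

\subsection{Construction of Example~\ref{ex:caps}}\label{sec:caps}

Let $\Omega=\ball(0,1)$ and $0\le\alpha<1$. We choose unit vectors $z_j$ and radii $r_j\in(0,\frac13)$ such that the balls $\ball(z_j,3r_j)$ are pairwise disjoint and
\begin{equation}\label{eq:radii}
\sum_jr_j^s=\infty\qquad\text{for all }s<n-1 .
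\end{equation}
To do so, start from a sequence of disjoint balls centred on $\bO$. For small $r$, the $m$-th of them contains at least $c_mr^{1-n}$ disjoint balls of radius $3r$ centred on $\bO$, and we take $r$ so small that $c_mr^{-1/m}\ge1$.

Let $\chi$ be smooth and non-increasing, with $\chi(0)=1$ and $\chi=0$ on $[\frac12,\infty)$. Put
\[
u(x)\coloneqq\sum_jr_j^{1+\alpha}\chi\Big(\frac{1-x\cdot z_j}{r_j^2}\Big)\quad(x\in\cO),\qquad g(x)\coloneqq\sum_jr_j^{1+\alpha}\chi\Big(\frac{|x-z_j|^2}{2r_j^2}\Big)\quad(x\in\R^n).
\]
On $\cO$ we have $|x-z_j|^2\le2(1-x\cdot z_j)$, with equality on $\bO$. So the $j$-th terms vanish outside $\ball(z_j,r_j)$, and $u=g$ on $\bO$. As the supports are disjoint, $g$ is Lipschitz for $\alpha=0$ and of class $\hold^{1,\alpha}$ for $\alpha>0$. The integral $\int_\Omega|\nabla u|^q\dif x$ is comparable to $\sum_jr_j^{\,n+1-q(1-\alpha)}$. This sum is finite for $q=1$, so that $u\in\sobo^{1,1}_g$, and by \eqref{eq:radii} it is infinite for $q>2/(1-\alpha)$.

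It remains to show that $u$ is a minimiser. Let $\zeta$ be smooth and non-increasing, with $\zeta=1$ on $[0,1]$, $\zeta=0$ on $[3,\infty)$ and $|t\zeta'(t)|\le1$. For a unit vector $z$ and $\hat x\coloneqq x/|x|$, the field
\[
\sigma_z(x)\coloneqq\zeta(|x|)\,z+\frac{|x|\,\zeta'(|x|)}{n-1}\big(z-(z\cdot\hat x)\hat x\big)
\]
is smooth and divergence-free, and it equals $z$ on $\ball(0,1)$. Its radial and tangential parts are those of $z$ multiplied by factors in $[-1,1]$, so $|\sigma_z|\le1$. Hence $\sigma(x)\coloneqq\sum_j\sigma_{z_j}((x-z_j)/r_j)$ is divergence-free in the sense of distributions, with $|\sigma|\le1$ and $\sigma\cdot\nabla u=|\nabla u|$. For every $w\in\sobo^{1,1}_g$ we get
\[
\int_\Omega|\nabla w|\dif x\ge\int_\Omega\sigma\cdot\nabla w\dif x=\int_\Omega\sigma\cdot\nabla u\dif x=\int_\Omega|\nabla u|\dif x .
\]
By Lemma~\ref{lem:relax}, $u$ solves \eqref{eq:LGP}. \qed

\subsection{Proof of Proposition~\ref{prop:nec}}

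Suppose that $0\in\bO$ and $H(0)\le0$. Fix $\chi\in\hold_c^\infty(\ball(0,1);[0,1])$ with $\chi(0)=1$. For small $r>0$, let $g(x)\coloneqq\chi(x/r)$, and let $u$ be the solution provided by the hypothesis. Then $\int_\Omega|\nabla u|^2\dif x\le Cr^{n-3}$, and after a truncation we may assume $0\le u\le1$.

We first show that $u$ vanishes outside $B\coloneqq\ball(0,r)$. Extended by zero, $u$ is a Sobolev function on $\R^n\setminus\overline B$. The divergence theorem for the field $u\,x/|x|$ gives
\[
\int_{\Omega\setminus B}|\nabla u|\dif x\ge\int_{\Omega\cap\partial B}u\dH+(n-1)\int_{\Omega\setminus B}\frac u{|x|}\dif x .
\]
Comparison with the competitor $u\mathbf 1_B$ shows that the last integral is zero.

On $\Omega\cap B$, the unit field $Z\coloneqq-\nabla d$ satisfies $\di Z\le\varepsilon_r$, where $0<\varepsilon_r\to0$ as $r\to0$. Let $\nabla'u$ be the part of $\nabla u$ orthogonal to $Z$. Comparison with $w=0$ in Definition~\ref{def:gen} yields
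\[
\int_\Omega|\nabla u|\dif x\le\int_{\bO}g\dH\le\int_\Omega\nabla u\cdot Z\dif x+\varepsilon_r\int_\Omega u\dif x .
\]
Since $|\nabla'u|^2\le2|\nabla u|\,(|\nabla u|-\nabla u\cdot Z)$, the Cauchy--Schwarz inequality gives
\[
\Big(\int_\Omega|\nabla'u|\dif x\Big)^2\le C\varepsilon_r\,r^{n-1}\int_\Omega u\dif x .
\]
On the other hand, $u$ is supported in $\overline B$, so Poincar\'e's inequality on the level sets of $d$ gives $\int_\Omega u\dif x\le Cr\int_\Omega|\nabla'u|\dif x$. Combining the two estimates, we find
\[
\int_\Omega u^2\dif x\le\int_\Omega u\dif x\le C\varepsilon_r\,r^{n+1}.
\]
Therefore, with constants $c,C>0$ independent of $r$,
\[
c\,r^{n-1}\le\int_{\bO}g^2\dH=\int_\Omega\big(2u\,\nabla u\cdot Z+u^2\di Z\big)\dif x\le C\varepsilon_r^{1/2}\,r^{n-1},
\]
which is impossible for small $r$. \qed

\end{document}
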